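\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\sExt}{\mathcal{E}\mathit{xt}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\idealm}{\mathfrak{m}}
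\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\title[Index one covers of klt threefolds]{On index one covers of klt threefolds in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The index one cover of a klt singularity is canonical whenever the index is prime to the residue characteristic $p$.
Kawamata removed this condition for surfaces in characteristic $p \geq 5$.
We remove it for threefolds with $p \geq 13$, in both positive and mixed characteristic,
and we show that the statement fails for every $p \leq 11$.
The result holds for all cyclic covers of klt pairs with standard coefficients.
As an application, a strictly Henselian klt threefold singularity with $p \geq 13$ has a finite canonical cover with torsion-free class group.
We also show that any such bound on $p$ must grow doubly exponentially with the dimension.
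\end{abstract}

\maketitle

\section{Introduction}

An index one cover of a $\bQ$-Gorenstein singularity $X$ of index $n$ is the $\mu_n$-cover obtained by taking an $n$-th root of a generator of $\cO_X(nK_X)$.
If $n$ is invertible on $X$, the cover is \'etale in codimension one, and it is canonical as soon as $X$ is klt.
This reduces many questions on klt singularities to the case where $K_X$ is Cartier.

If the residue characteristic $p$ divides $n$, the cover is inseparable or may be wildly ramified.
Its singularities depend on the generator, and even its normality is unclear.
Kawamata \cite[Theorem 1]{Kaw99} proved that an index one cover of a klt surface singularity is canonical if $p \geq 5$ and the generator is general,
and he gave counterexamples for $p = 2,3$.
Carvajal-Rojas \cite{Car22} proved that cyclic covers of strongly $F$-regular singularities are strongly $F$-regular.
This does not settle dimension three, where there are klt singularities that are not $F$-pure in every characteristic \cite{CTW18}.
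For klt threefolds in characteristic $p > 5$, quasi-\'etale covers and unipotent torsors were treated by Carvajal-Rojas--St\"abler \cite{CS20}.
To our knowledge the case of $\mu_p$-covers has remained open, even for large $p$.

We determine the characteristics in which Kawamata's theorem extends to threefolds.
The answer differs from the bound $p > 5$ familiar from the minimal model program and from vanishing theorems.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:index one}] \label{thm:intro}
Let $R$ be a three-dimensional excellent normal local ring with a dualizing complex, whose residue field is perfect of characteristic $p \geq 13$.
Suppose $X = \Spec R$ is klt.
\begin{itemize}
\item Every cyclic cover of $X$ attached to a torsion element of $\Cl(X)$ is normal and klt.
\item Every index one cover of $X$ is Gorenstein and canonical.
\end{itemize}
The same holds for klt pairs with standard coefficients.
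\end{thm}

The ring $R$ may have mixed characteristic, and the generator need not be general.
Let $(s_1,s_2,\dots) = (2,3,7,43,\dots)$ be Sylvester's sequence, $s_{i+1} = s_1 \cdots s_i + 1$.

\begin{thm}[Theorem \ref{thm:examples}]
Let $d \geq 3$, and let $p$ be a prime with $5 \leq p < 2(s_d - 1)$.
There is a $d$-dimensional klt singularity in characteristic $p$ none of whose index one covers is log canonical.
\end{thm}

For $d = 3$ this applies to $p = 5,7,11$.
Together with the products of Kawamata's surfaces with a line, it shows that Theorem \ref{thm:intro} fails for every $p < 13$.

Theorem \ref{thm:intro} can be applied repeatedly, and the process stops.

\begin{thm}[Theorem \ref{thm:tower} and Corollary \ref{cor:maximal}]
Let $X$ be as in Theorem \ref{thm:intro}, with $R$ strictly Henselian.
Then $X$ has a finite cover $X^*$ that is Gorenstein and canonical and has torsion-free class group.
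Every torsor over the regular locus of $X^*$ under a finite linearly reductive group scheme over $X^*$ extends to $X^*$.
\end{thm}

In Section \ref{sec:reduction} we restrict a $\mu_p$-cover to the exceptional divisor of a plt blow-up.
This reduces Theorem \ref{thm:intro} to a global statement on log del Pezzo surfaces (Theorem \ref{thm:del Pezzo}), which is proved in Section \ref{sec:del Pezzo}.
The difficulty lies at the points of the cover that are not fixed by $\mu_p$.
There the cover has an equation $y^p = h$, and nothing local restricts $h$.
We show that the ampleness of the anticanonical divisor forces the log canonical threshold of $h$ to be at least $1 - 2/p$.
On the other hand, this threshold is either $1$ or at most $5/6$.
The inequality $1 - 2/p > 5/6$ is the origin of the bound $p \geq 13$.
Sections \ref{sec:threefolds} and \ref{sec:towers} contain the results on threefolds, and Section \ref{sec:examples} the examples.

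\medskip

In what follows $k$ is an algebraically closed field of characteristic $p > 0$.
Unless otherwise stated, schemes are integral and essentially of finite type over $k$, or over an excellent local ring with residue field $k$ that has a dualizing complex.
A \emph{pair} $(Y,B)$ consists of a normal scheme $Y$ and a $\bQ$-divisor $B$ with $K_Y + B$ $\bQ$-Cartier.
The words klt, plt and lc include the condition $B \geq 0$.
We write $A_{Y,B}(v)$ for the log discrepancy of a divisorial valuation $v$.
The \emph{standard coefficients} are the numbers $1 - 1/m$ with $m \in \bZ_{\geq 1}$.
A \emph{log Fano pair} is a klt pair $(Y,B)$, projective over $k$, with $-(K_Y + B)$ ample.

\section{Preliminaries}

\subsection{Covers of prime degree}

Let $(Y,B)$ be a pair with function field $K$, let $l$ be a prime, and let $f \in K$ be an element that is not an $l$-th power.
Let $\pi \colon Y' \to Y$ be the normalization in $K' = K[z]/(z^l - f)$, and define
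\[
T_f \colon K' \to K, \qquad T_f\Bigl(\sum_{i=0}^{l-1} a_i z^i\Bigr) = a_0 .
\]
Through $\pi_* \omega_{Y'} = \sHom(\pi_* \cO_{Y'}, \omega_Y)$,
a nonzero rational section $\omega$ of $\omega_Y$ gives the rational section $\omega' = (a \mapsto T_f(a) \omega)$ of $\omega_{Y'}$.
The divisor $R_f = \divisor(\omega') - \pi^* \divisor(\omega)$ does not depend on $\omega$.

\begin{defn}
The \emph{$f$-cover} of $(Y,B)$ is the pair $(Y',B')$ with $B' = \pi^* B - R_f$.
It satisfies $K_{Y'} + B' = \pi^*(K_Y + B)$.

For $l = p$, we call $f$ \emph{admissible} if $B \geq 0$ and $B$ has coefficient at least $1 - 1/p$ along every prime divisor at which the order of $f$ is prime to $p$.
\end{defn}

The cover does not change if we multiply $f$ by an $l$-th power or raise it to a power prime to $l$.
When $K$ has characteristic $l$, the map $\omega \mapsto \omega'$ is the identification of top forms under a $\mu_p$-quotient described in \cite[Section 2.3]{Mat23} (see also \cite{RS76}).
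We also follow \cite{Mat23} in treating fixed and non-fixed points separately, using at the latter a function $y$ such that $1+y$ has weight one.

Let $v'$ be a divisorial valuation over $Y'$.
It extends a divisorial valuation $v$ over $Y$, with some ramification index $e$.
Let $r_f(v')$ be the coefficient of $v'$ in $R_f$, computed on a model on which $v$ is a divisor. Then
\begin{equation} \label{eq:discrepancy}
A_{Y',B'}(v') = e A_{Y,B}(v) - (e - 1 - r_f(v')).
\end{equation}
Put $\cA_v = \bigoplus_{i=0}^{l-1} \{ a \in K \mid v(a) + i v(f)/l \geq 0 \} z^i$.

\begin{lem} \label{lem:codim one}
\begin{enumerate}
\item \label{item:ramified}
If $l \nmid v(f)$, then $\cA_v$ is a discrete valuation ring, $e = l$, and $r_f(v') = l - 1$.
\item \label{item:conductor}
If $l \mid v(f)$, then $r_f(v') = -c$, where $c \geq 0$ is the order at $v'$ of the conductor of $\cA_v$.
If $l \neq p$, then $\cA_v$ is \'etale over $\cO_v$.
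If $K$ has characteristic $l > 2$, then $c$ is even.
\item \label{item:inequality}
We have $A_{Y',B'}(v') \leq e A_{Y,B}(v)$, with equality if $l \neq p$.
If $f$ is admissible, then $B' \geq 0$.
\item \label{item:h}
Suppose $K$ has characteristic $l = p$ and $f = 1 + h$ with $v(h) > 0$.
Let $y = z - 1$, so that $y^p = h$, and let $(Y',B'_h)$ be the $h$-cover of $(Y,B)$. Then
\[
A_{Y',B'}(v') = A_{Y',B'_h}(v') - (p-1) v'(y) \leq e \Bigl( A_{Y,B}(v) - \Bigl(1 - \frac1p\Bigr) v(h) \Bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $f \in \cO_v$, then $\Hom(\cO_v[z], \cO_v)$ is freely generated over $\cO_v[z]$ by the coefficient of $z^{l-1}$, which is the map $a \mapsto T_f(z^{1-l} a)$.

(\ref{item:ramified}) We may assume $v(f) = 1$. Then $\cA_v = \cO_v[z]$ has uniformizer $z$.

(\ref{item:conductor}) We may assume $v(f) = 0$. Then $\cA_v = \cO_v[z]$, its dual is generated by $T_f$,
and the dual of its normalization $\cO'$ is $\mathfrak{c} \cdot T_f$, where $\mathfrak c$ is the conductor.
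Since $\cA_v$ is Gorenstein, the length of $\cO'/\mathfrak{c}$ over $\cA_v$ is twice that of $\cA_v/\mathfrak{c}$.
In characteristic $l$ the former length is $c$ or $lc$.

(\ref{item:inequality}) This follows from (\ref{item:ramified}), (\ref{item:conductor}) and \eqref{eq:discrepancy}.

(\ref{item:h}) Both $T_f$ and $a \mapsto T_h(y^{1-p} a)$ generate the dual of $\cO_v[z] = \cO_v[y]$.
Hence $r_f(v') = r_h(v') - (p-1) v'(y)$.
For the inequality apply (\ref{item:inequality}) to $h$.
\end{proof}

In particular, if $v$ is a prime divisor on $Y$ with coefficient $b$ in $B$, then the coefficient of $v'$ in $B'$ is
\begin{equation} \label{eq:coefficient}
1 - l(1-b) \quad \text{if } l \nmid v(f), \qquad eb + c \quad \text{if } l \mid v(f).
\end{equation}

For a prime divisor $E$ with coefficient one in $B$, we write $E^\nu$ for its normalization and $B_E = \Diff_{E^\nu}(B - E)$ for the different.

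\begin{lem} \label{lem:adjunction}
Let $l = p$, and let $E$ be a prime divisor with coefficient one in $B$. Suppose that either
\begin{itemize}
\item[(a)] $p \nmid v_E(f)$, or
\item[(b)] $v_E(f) = 0$ and $\bar f = f|_E$ is not a $p$-th power.
\end{itemize}
Then there is a unique prime divisor $E'$ over $E$, and it has coefficient one in $B'$.
The pair $(E'^\nu, B'_{E'})$ is isomorphic to $(E^\nu, B_E)$ in case \textup{(a)}, and is its $\bar f$-cover in case \textup{(b)}.
\end{lem}

\begin{proof}
In both cases $\cA_{v_E}$ is a discrete valuation ring and $r_f(E') = e - 1$. This gives the first assertion.
The map $T_f$ sends this ring to $\cO_{v_E}$ and its maximal ideal to the maximal ideal.
The induced map $\bar T$ of residue fields is the identity in case (a), and is $T_{\bar f}$ in case (b).

Take $\omega$ with a simple pole along $E$. Then $\omega'$ has a simple pole along $E'$.
By definition $\Tr(a \omega') = T_f(a) \omega$.
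Since traces commute with residues, we have $\Tr(\bar a \Res \omega') = \bar T(\bar a) \Res \omega$ for $a \in \cA_{v_E}$.
Thus $\Res \omega'$ is the section attached to $\Res \omega$ by $\bar T$.
Now restrict the equality $\divisor(\omega') + B' = \pi^*(\divisor(\omega) + B)$ to $E'^\nu$.
It says that $\divisor(\Res \omega') + B'_{E'}$ is the pullback of $\divisor(\Res \omega) + B_E$, as required.
\end{proof}

\subsection{Results from birational geometry}

In this subsection assume $p > 5$. We use the following theorems.

\begin{thm} \label{thm:known}
\begin{enumerate}
\item \label{known:CM} \textup{(\cite[Theorems 3 and 19]{BK23})}
Let $(Y, E + B)$ be a plt pair of dimension at most $3$, with $E$ a prime divisor. Then $E$ is normal.
If $G$ is a $\bQ$-Cartier $\bQ$-divisor whose fractional part satisfies $\{G\} \leq B$, then $\cO_Y(\floor{G})$ is Cohen--Macaulay.
Klt singularities of dimension $3$ are Cohen--Macaulay.
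\item \label{known:inversion} \textup{(\cite[Corollary 10.1]{BMP23}, \cite[Theorem 5.1]{Tan18})}
Let $(Y,B)$ be a pair of dimension at most $3$ with $B \geq 0$, and let $E$ be a $\bQ$-Cartier prime divisor with coefficient one in $B$.
If $(E^\nu, B_E)$ is lc, then $(Y,B)$ is lc near $E$.
\item \label{known:KV} \textup{(\cite[Theorem 1.1]{ABL22})}
Let $(S,\Delta)$ be a log Fano surface and $L$ a Weil divisor.
If $L - (K_S + \Theta)$ is ample for some klt pair $(S,\Theta)$, then $H^1(S, \cO_S(L)) = 0$.
\item \label{known:BS} \textup{(\cite[Theorem 1.2]{Kwk22})}
Let $S$ be a projective klt surface over $k$ with $\kappa(S,K_S) = -\infty$, and let $C$ be a big Weil divisor.
Then $(\Omega^1_S \otimes \cO_S(-C))^{**}$ has no nonzero global section.
\end{enumerate}
\end{thm}

\begin{rem} \label{rem:plt inversion}
In (\ref{known:inversion}), suppose that $(E^\nu,B_E)$ is klt and that $Y$ is projective over an affine scheme. Then $(Y,B)$ is plt near $E$.
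Indeed, if the center of $v \neq v_E$ meets $E$, take an effective Cartier divisor $G$ containing this center but not $E$.
Applying (\ref{known:inversion}) to $B + \varepsilon G$ gives $A_{Y,B}(v) \geq \varepsilon v(G) > 0$.
\end{rem}

Recall also \cite[Section 3.3]{Kol13} that if $(Y, E + \sum b_i B_i)$ is plt at a codimension one point of $E$, the coefficient of the different at that point is
\begin{equation} \label{eq:different}
1 - \frac1m + \frac1m \sum n_i b_i < 1 .
\end{equation}
Here $m \geq 1$ and $n_i \geq 0$ are integers, and $n_i > 0$ exactly when $B_i$ contains the point.
If all $b_i \geq 1/2$, then $\sum n_i \leq 1$. In particular adjunction preserves standard coefficients.

The next lemma is known; see \cite[Lemma 1]{Xu14}, \cite[Proposition 2.15]{GNT19} and \cite[Lemma 5.11]{LP26}.
We recall the argument in the generality we need.

\begin{lem} \label{lem:plt blow-up}
Let $(X,\Delta)$ be a local klt pair of dimension $2$ or $3$ with closed point $x$.
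There is a projective birational morphism $g \colon Y \to X$ whose exceptional locus is a prime divisor $E = g^{-1}(x)$,
such that $-E$ is $\bQ$-Cartier and ample and $(Y, E + \Delta_Y)$ is plt, where $\Delta_Y = g^{-1}_* \Delta$.
\end{lem}

\begin{proof}
Take a projective log resolution $\mu \colon W \to X$ of $\Delta$ and $\idealm_x$ with an effective exceptional divisor $F$ such that $-F$ is ample \cite{KW21}.
Write $\idealm_x \cO_W = \cO_W(-H)$ and $K_W + \Delta_W = \mu^*(K_X + \Delta)$.
After perturbing $F$, we find $G = tH + \varepsilon F$ with $t, \varepsilon > 0$ such that $\Delta_W + G$ has coefficient one along a single divisor $E$, lying over $x$, and smaller coefficients elsewhere.
Let $L \sim_{\bQ} -G$ be general and effective (\cite[Theorem 2.17]{BMP23}), and put $M = \mu_* L$.
Then $\mu^* M = L + G$, so $(X, \Delta + M)$ is lc and $E$ is its only lc place.

For small $\delta > 0$, the pair $(X, \Delta + (1-\delta) M)$ is klt and $E$ has log discrepancy less than $1$.
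By the minimal model program and the base point free theorem (\cite{BMP23}, \cite{Tan18}), we can extract $E$ alone and then pass to the ample model $Y$ of $-E$ over $X$.
The pair $(Y, E + \Delta_Y + g^{-1}_* M)$ is crepant to $(X,\Delta + M)$, hence plt. So is $(Y, E + \Delta_Y)$.
\end{proof}

We call $g$ a \emph{plt blow-up}. We have
\begin{equation} \label{eq:plt blow-up}
K_Y + E + \Delta_Y = g^*(K_X + \Delta) + aE, \qquad a > 0.
\end{equation}
Hence $(E, \Delta_E)$, with $\Delta_E = \Diff_E(\Delta_Y)$, is a log Fano pair.

\section{Restriction to the exceptional divisor} \label{sec:reduction}

In this section $p > 5$, $(X,\Delta)$ is a local klt pair of dimension $d \in \{2,3\}$ with standard coefficients, and $g \colon Y \to X$ is a plt blow-up.
Then $\Delta_E$ has standard coefficients.

We begin with a form of the restriction sequence of Hacon--Witaszek \cite[Section 3]{HW19}.

\begin{lem} \label{lem:restriction}
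Let $G$ be a $\bQ$-Cartier $\bQ$-divisor on $Y$ with $\{G\} \leq \Delta_Y$, whose support does not contain $E$.
Restriction of functions gives an exact sequence
\[
0 \to \cO_Y(\floor{G} - E) \to \cO_Y(\floor{G}) \to \cO_E(\floor{G|_E}) \to 0,
\]
and we have $\{G|_E\} \leq \Delta_E$.
\end{lem}

\begin{proof}
The first two sheaves are Cohen--Macaulay by Theorem \ref{thm:known}(\ref{known:CM}).
Their quotient is therefore a reflexive subsheaf $\cO_E(L)$ of the function field of $E$.
Since $\divisor(u) + G \geq 0$ implies $\divisor(u|_E) + G|_E \geq 0$, we have $L \leq G|_E$.

Take $\omega$ with a simple pole along $E$, and let $K_Y = \divisor(\omega)$ and $K_E = \divisor(\Res \omega)$.
The divisor $G^* = K_Y + E + \Delta_Y - G$ satisfies the same hypotheses as $G$, and $\floor{G^*} = K_Y + E - \floor{G}$.
Applying $\sHom(-,\omega_Y)$ to the sequence defining $\cO_E(L)$, we get
\[
\cO_E(K_E - L) = \sExt^1(\cO_E(L), \omega_Y) = \cO_Y(\floor{G^*}) / \cO_Y(\floor{G^*} - E).
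\]
By the first paragraph, $K_E - L \leq G^*|_E = K_E + \Delta_E - G|_E$.
Thus $0 \leq G|_E - L \leq \Delta_E$. As $\floor{\Delta_E} = 0$, this gives $L = \floor{G|_E}$.
\end{proof}

\begin{prop} \label{prop:reduction}
Let $f$ be admissible for $(X,\Delta)$, and suppose that $D = \frac1p \divisor(f)$ is not a principal divisor.
Assume that the cover of $(E,\Delta_E)$ defined by any admissible function is klt.
Then the $f$-cover of $(Y, E + \Delta_Y)$ is plt, and the $f$-cover of $(X,\Delta)$ is klt.
\end{prop}

\begin{proof}
First suppose $p \mid v_E(f)$. We may assume $v_E(f) = 0$.
Let $D_Y = \frac1p \divisor_Y(f)$, so that $D_Y|_E = \frac1p \divisor(\bar f)$.
We show that $\bar f$ is not a $p$-th power and is admissible for $(E,\Delta_E)$.

Let $t$ be a function with $v_E(t) = 1$, and put $G_j = D_Y - jE + j \divisor(t)$ for $j \geq 1$.
By Lemma \ref{lem:restriction},
\[
\cO_Y(\floor{D_Y} - jE) / \cO_Y(\floor{D_Y} - (j+1)E) \cong \cO_E(\floor{G_j|_E}),
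\]
and $\Theta_j = \Delta_E - \{G_j|_E\}$ is effective.
The divisor
\[
\floor{G_j|_E} - (K_E + \Theta_j) \sim_{\bQ} -jE|_E - (K_E + \Delta_E)
\]
is ample. So these quotients have $H^1 = 0$, by Theorem \ref{thm:known}(\ref{known:KV}) if $d = 3$ and by degree if $d = 2$.
Serre vanishing and descending induction on $j$ give $H^1(Y, \cO_Y(\floor{D_Y} - E)) = 0$.

Suppose $\bar f = w^{-p}$. Then $w$ is a section of $\cO_E(D_Y|_E)$, and it lifts to a section $u$ of $\cO_Y(\floor{D_Y})$.
The effective $\bQ$-Cartier divisor $\divisor(u) + D_Y$ restricts to zero on $E$, so it is disjoint from $E$.
As $E$ contains all closed points of $Y$, this divisor is zero. Then $D$ is principal, a contradiction.

Lemma \ref{lem:restriction} also gives $\{i D_Y|_E\} \leq \Delta_E$ for every integer $i$. This says that $\bar f$ is admissible.

\medskip

We have shown that one of the two cases of Lemma \ref{lem:adjunction} always applies.
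Let $\rho \colon (Y',B') \to (Y, E + \Delta_Y)$ be the $f$-cover. Then $B' \geq 0$, and $(E'^\nu, B'_{E'})$ is klt in both cases.
The divisor $E'$ is $\bQ$-Cartier and contains all closed points of $Y'$. So $(Y',B')$ is plt by Remark \ref{rem:plt inversion}.
Let $(X',\Delta')$ be the $f$-cover of $(X,\Delta)$. By \eqref{eq:plt blow-up},
\[
A_{X',\Delta'}(v') = A_{Y',B'}(v') + a \, v'(\rho^* E) > 0
\]
for every divisorial valuation $v'$.
\end{proof}

The case $d = 2$ gives a variant of Kawamata's theorem for pairs.

\begin{cor} \label{cor:surface}
Let $d = 2$. If $f$ is admissible and $\frac1p \divisor(f)$ is not principal, then the $f$-cover of $(X,\Delta)$ is klt.
\end{cor}

\begin{proof}
We have $E \cong \bP^1$. Let $\varphi$ be admissible for $(E,\Delta_E)$.
It has order prime to $p$ at two or more points, say at $0$ and $\infty$.
Since $2(1 - 1/p) + 1/2 > 2$, the divisor $\Delta_E$ is supported on these two points.
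Thus we may assume that $\varphi$ is the coordinate of $\bP^1$.
All conductors then vanish, and the cover is klt by \eqref{eq:coefficient}.
\end{proof}

\section{\texorpdfstring{$\mu_p$}{mu\_p}-covers of log del Pezzo surfaces} \label{sec:del Pezzo}

This section is devoted to the following theorem.

\begin{thm} \label{thm:del Pezzo}
Suppose $p \geq 13$. Let $(S,\Delta)$ be a log Fano surface with standard coefficients, and let $f$ be admissible.
Then the $f$-cover $(S',\Delta')$ is klt.
\end{thm}

\subsection{Three lemmas on surfaces}

The first lemma is well known in characteristic $0$ (see \cite{Kol94}), and the usual proof applies.

\begin{lem} \label{lem:gap}
Let $(S,\Delta)$ be a klt surface pair over $k$ with standard coefficients, and let $H$ be an effective Cartier divisor.
If $(S,\Delta + H)$ is not lc at a point $s$, then the log canonical threshold $c$ of $H$ at $s$ is at most $5/6$.
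\end{lem}

\begin{proof}
Suppose $5/6 < c < 1$. Then near $s$ the divisor $H$ is reduced and has no common component with $\Delta$, so $s$ is an isolated lc center of $(S,\Delta + cH)$.
On a dlt modification, take an exceptional curve $G$ meeting the strict transform of $H$.
By adjunction $G \cong \bP^1$, and the different on $G$ has degree $2$.
By \eqref{eq:different}, some number $r \geq 1$ of its coefficients have the form $1 - (1-c)/m$, and thus lie in $(5/6,1)$.
The others are standard or equal to $1$.
Hence $r \leq 2$, and the sum of the others lies in $(1,7/6)$ if $r = 1$ and in $(0,1/3)$ if $r = 2$.
Neither interval contains such a sum.
\end{proof}

The second lemma is the main global input.
In characteristic $0$, Nadel vanishing shows that the non-klt scheme of a pair with anti-ample log canonical divisor has only constant functions.
The lemma replaces this form of the connectedness principle, and holds for every $p$.

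\begin{lem} \label{lem:no section}
Let $T$ be a normal $\bQ$-factorial projective unirational surface over $k$, let $E$ be a prime divisor on $T$, and let $j \geq 1$ be an integer.
Let $B = bE + B_0$ with $b \geq j+1$, $B_0 \geq 0$ and $\floor{B_0} = 0$.
If $-(K_T + B)$ is nef and big, then
\[
H^0\bigl(T, \cO_T(-jE)/\cO_T(-(j+1)E)\bigr) = 0 .
\]
\end{lem}

\begin{proof}
Let $Q_T$ be the quotient sheaf in the statement. It is torsion-free on $E$. Put
\[
F_T = \sExt^1(Q_T, \omega_T) = \cO_T(K_T + (j+1)E) / \cO_T(K_T + jE).
\]
By Serre duality $h^0(Q_T) = h^1(F_T)$.

The minimal resolution of $T$ has big anticanonical divisor. It is thus ruled, and rational because it is unirational.
By \cite{TVV11} it is a Mori dream space, and hence so is $T$ \cite{Oka16}.
We run a $(-E)$-MMP.

Let $\varphi \colon T \to T_1$ be a birational step. It contracts a curve $C$ with $E \cdot C > 0$, so $C \neq E$.
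The images $E_1$ and $B_1$ of $E$ and $B$ satisfy the hypotheses of the lemma.
We claim that $h^1(F_T) = h^1(F_{T_1})$.

Since $(K_T + B) \cdot C \leq 0$, for $i = j, j+1$ we have
\[
\varphi^*(K_{T_1} + iE_1) \leq \varphi^*(K_{T_1} + B_1) \leq K_T + B .
\]
The coefficient of $C$ in $B$ is less than $1$, so $\floor{\varphi^*(K_{T_1} + iE_1)} \leq K_T + iE$. Therefore
\[
\varphi_* \cO_T(K_T + iE) = \cO_{T_1}(K_{T_1} + iE_1) \qquad (i = j, j+1).
\]
Moreover $R^1 \varphi_* \cO_T(K_T + jE) = 0$, because $E$ is $\varphi$-nef.
To see this, take a resolution $\mu \colon W \to T$ and let $L = K_W + \lceil j \mu^* E \rceil$.
Then $R^1 (\varphi\mu)_* \cO_W(L) = 0$ by \cite[Theorem 10.4]{Kol13}, so $R^1 \varphi_* (\mu_* \cO_W(L)) = 0$,
and $\mu_* \cO_W(L)$ has finite colength in $\cO_T(K_T + jE)$.
It follows that $\varphi_* F_T = F_{T_1}$. As $\varphi$ is finite on $E$, the claim follows.

We may thus assume that the MMP has ended.
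If $T$ has a fibration onto a curve with $E$ horizontal, then a general fiber $C$ satisfies $(K_T + B) \cdot C \geq -2 + b \geq 0$, contradicting bigness.
So $T$ has Picard number one and $E^2 > 0$.
A nonzero section of $Q_T$ would give an effective divisor of degree $-jE^2 < 0$ on the normalization of $E$. Hence there is none.
\end{proof}

\begin{lem} \label{lem:conductor of curve}
Let $C$ be an integral curve on a normal $\bQ$-factorial projective surface $S$.
Let $\nu \colon C^\nu \to C$ be its normalization and $\delta = \Diff_{C^\nu}(0)$.
Then $\nu_* \cO_{C^\nu}(-\floor{\delta}) \subset \cO_C$.
Moreover $(K_S + C) \cdot C \geq -2$, and if this number is negative then $C \cong \bP^1$.
\end{lem}

\begin{proof}
The residue map $\cO_S(K_S + C) \to \omega_C$ is surjective, so local sections of $\omega_C$ have poles bounded by $\floor{\delta}$ on $C^\nu$.
Thus multiplication by $\nu_* \cO_{C^\nu}(-\floor{\delta})$ maps $\omega_C$ into $\nu_* \omega_{C^\nu} \subset \omega_C$.
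The first assertion follows from $\sHom(\omega_C,\omega_C) = \cO_C$.

We have $\delta \geq 0$ and $(K_S + C) \cdot C = 2g(C^\nu) - 2 + \deg \delta$.
If this is negative, then $C^\nu \cong \bP^1$ and $\deg \floor{\delta} \leq 1$, and the first assertion shows that $\nu$ is an isomorphism.
\end{proof}

\subsection{Isolated non-klt points}

\begin{prop} \label{prop:isolated}
In the situation of Theorem \ref{thm:del Pezzo}, assume $\floor{\Delta'} = 0$.
\begin{enumerate}
\item \label{isolated:lc}
Let $s$ be a closed point at which $\frac1p \divisor(f)$ is principal.
Multiply $f$ by a $p$-th power so that $f = 1 + h$ with $h \in \idealm_s$, and let $H = \divisor(h)$.
Then $(S, \Delta + H)$ is lc at $s$.
\item \label{isolated:klt} The pair $(S',\Delta')$ is klt.
\end{enumerate}
\end{prop}

\begin{proof}
(\ref{isolated:lc})
Suppose not. By Lemma \ref{lem:gap} and $5/6 < 1 - 2/p$, the pair $(S, \Delta + (1 - 2/p) H)$ is not lc at $s$.
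So there is a divisorial valuation $v$ centered at $s$ with $A_{S,\Delta}(v) < (1 - 2/p) v(h)$.
Let $v'$ be its extension, let $y = h^{1/p}$, and put $j = v'(y) = e v(h)/p \geq 1$.
By Lemma \ref{lem:codim one}(\ref{item:h}),
\[
A_{S',\Delta'}(v') \leq - e v(h)/p = -j .
\]
Since $S$ has rational singularities, there is a $\bQ$-factorial projective surface $S_1 \to S$ whose only exceptional curve is $v$.
Let $T$ be its normalization in the function field of $S'$, and let $E \subset T$ be the curve of $v'$.
As $T \to S_1$ is purely inseparable and $S$ is rational, $T$ is $\bQ$-factorial and unirational.

Write $K_T + B$ for the pullback of $K_{S'} + \Delta'$. Then $-(K_T + B)$ is nef and big.
The coefficient of $E$ in $B$ is at least $j+1$, and the other coefficients lie in $[0,1)$.
The function $y$ is regular near $E$ and has order exactly $j$ along $E$.
It therefore gives a nonzero global section of $\cO_T(-jE)/\cO_T(-(j+1)E)$. This contradicts Lemma \ref{lem:no section}.

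(\ref{isolated:klt})
By Corollary \ref{cor:surface} it suffices to consider a valuation $v$ centered at a point $s$ as in (\ref{isolated:lc}).
We work near $s$. The divisor $H$ is reduced, and its components have coefficient one in $\Delta + H$. So $h$ is admissible for $(S,\Delta + H)$.
Apply Lemma \ref{lem:adjunction}(a) to a component of $H$ through $s$.
By Theorem \ref{thm:known}(\ref{known:inversion}), the $h$-cover of $(S,\Delta + H)$ is lc over $s$.
For the $h$-cover $(S',\Delta'_h)$ of $(S,\Delta)$ this means $A_{S',\Delta'_h}(v') \geq v'(h) = p v'(y)$.
Lemma \ref{lem:codim one}(\ref{item:h}) gives $A_{S',\Delta'}(v') \geq v'(y) > 0$.
\end{proof}

\subsection{Non-klt curves}

\begin{proof}[Proof of Theorem \ref{thm:del Pezzo}]
By Proposition \ref{prop:isolated} it remains to show $\floor{\Delta'} = 0$.
Suppose that a curve $\Gamma'$ has coefficient at least $1$ in $\Delta'$, and let $\Gamma \subset S$ be its image.
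By \eqref{eq:coefficient} this coefficient has the form $eb + c$.
Either $c > 0$, and then $c \geq 2$ by Lemma \ref{lem:codim one}(\ref{item:conductor}), or $c = 0$, $e = p$ and $b \geq 1/2$.
In both cases the coefficient is at least $2$.

\medskip

\emph{Step 1. Reduction to Picard number one.}
Run a $(-\Gamma)$-MMP on $S$.
It does not contract $\Gamma$, and it preserves the hypotheses of the theorem and the coefficient of $\Gamma'$.
It cannot end with a fibration onto a curve, since $\Gamma'$ would then be horizontal and $K_{S'} + \Delta'$ would have nonnegative degree on the fibers of $S'$.
We may therefore assume that $S$ has Picard number one.

\medskip

\emph{Step 2. Vanishing of the conductors.}
By Corollary \ref{cor:surface}, $D = \frac1p \divisor(f)$ is principal at every point of $\Gamma$.
Since every curve meets $\Gamma$, the divisor $D$ is integral.
Hence on the smooth locus $f$ is locally a unit $u$ times a $p$-th power, and $df/f = du/u$ is a nonzero regular $1$-form.
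If $\cO_S[z]/(z^p - u)$ were not normal over the generic point of a curve $C$, then $du$ would vanish along $C$ by the Jacobian criterion.
As $C$ is ample, this is excluded by Theorem \ref{thm:known}(\ref{known:BS}).

So all conductors vanish, and the $f$-cover of the log Fano pair $(S,0)$ is $(S',0)$.
In particular Proposition \ref{prop:isolated} applies to $(S,0)$.
Along $\Gamma$ we have $e = p$ and $b \geq 1/2$.
Thus $\pi^* \Gamma = p \Gamma'$, the morphism $\Gamma' \to \Gamma$ is birational and bijective, and $-K_S \equiv \lambda \Gamma$ with $\lambda > 1/2$.

\medskip

\emph{Step 3. Smoothness of $\Gamma$.}
Since $K_{S'} = \pi^* K_S$, we have
\[
(K_{S'} + \Gamma') \cdot \Gamma' = -\Bigl(\lambda - \frac1p\Bigr) \Gamma^2 < 0 .
\]
By Lemma \ref{lem:conductor of curve}, $\Gamma' \cong \bP^1$ and $\Gamma^2 \leq 2/(\lambda - 1/p)$.
So $\Gamma$ is unibranch with normalization $\Gamma'$, and its different $\delta$ on $S$ satisfies
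\[
\deg \delta = 2 + (1 - \lambda) \Gamma^2 < 2 + \frac{2p}{p-2} < 5 .
\]

Let $s \in \Gamma$, let $\idealm$ be the maximal ideal of $\cO_{\Gamma,s}$, and let $\tau$ be a uniformizer of $\Gamma'$ over $s$.
By Lemma \ref{lem:conductor of curve} we have $\tau^4 \cO_{\Gamma'} \subset \idealm$, hence $\tau^{12} \cO_{\Gamma'} \subset \idealm^3$.
Take $h$ and $H$ as in Proposition \ref{prop:isolated}(\ref{isolated:lc}).
Since $h = y^p$ on $S'$ and $p > 12$, we have $h|_\Gamma \in \idealm^3$.
Therefore $\cO_{\Gamma,s}/\idealm^3$ is a quotient of $\cO_{H,s}$.

The pair $(S,H)$ is lc at $s$, so $H$ is smooth or has a node at $s$ \cite[Theorem 2.31]{Kol13}.
If $\Gamma$ were singular at $s$, it would thus have embedding dimension two, and the quadratic part of its equation would be that of a node.
This is impossible for a unibranch curve. Hence $\Gamma \cong \bP^1$.

\medskip

\emph{Step 4. Conclusion.}
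The sheaf $\cO_S(D)$ is invertible along $\Gamma$ and numerically trivial, so $\cO_S(D)|_\Gamma \cong \cO_\Gamma$.
By Serre duality and Theorem \ref{thm:known}(\ref{known:KV}), $H^1(S, \cO_S(D - \Gamma)) = 0$.
Hence $\cO_S(D)$ has a nonzero section, and $D$ is principal.
Then $f$ is a $p$-th power, a contradiction.
\end{proof}

\section{Cyclic covers of klt threefolds} \label{sec:threefolds}

Let $X = \Spec R$ be normal and local, and let $\Delta = \sum (1 - 1/m_i) \Delta_i$.
An \emph{orbifold divisor} is a $\bQ$-divisor whose coefficient along $\Delta_i$ lies in $\frac{1}{m_i} \bZ$ and whose other coefficients are integers.
For example $K_X + \Delta$ is an orbifold divisor.

\begin{defn}
The \emph{order} of an orbifold divisor $D$ is the least $n \geq 1$ such that $nD$ is principal, if there is one.
For any $f$ with $\divisor(f) = nD$, we call
\[
X' = \Spec \bigoplus_{i=0}^{n-1} \cO_X(\floor{iD}) z^i, \qquad z^n = f,
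\]
a \emph{cyclic cover} attached to $D$. For $D = K_X + \Delta$ we call it an \emph{index one cover}.
\end{defn}

The grading is an action of $\mu_n$ with quotient $X$.
By the minimality of $n$, the $n$-th power of a homogeneous element of nonzero weight is never a unit of $R$.
Hence $X'$ is local and has the same residue field as $X$.

\begin{thm} \label{thm:main}
Let $R$ be a three-dimensional excellent normal local ring with a dualizing complex, whose residue field is perfect of characteristic $p \geq 13$.
Let $(X = \Spec R, \Delta)$ be a klt pair with standard coefficients, and let $\pi \colon X' \to X$ be a cyclic cover attached to an orbifold divisor $D$.
Then $X'$ is normal, and $\pi^*(K_X + \Delta) = K_{X'} + \Delta'$ for a klt pair $(X',\Delta')$ with standard coefficients.
\end{thm}

\begin{proof}
Strict Henselization affects neither the hypotheses, the order $n$ of $D$, nor the conclusion.
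So we may assume that the residue field is algebraically closed.
We use induction on $n$.

First suppose $n = l$ is prime.
The $f$-cover of $(X,\Delta)$ is klt.
For $l \neq p$ this follows from Lemma \ref{lem:codim one} and \eqref{eq:coefficient}.
For $l = p$ the function $f$ is admissible, and it follows from Proposition \ref{prop:reduction} and Theorem \ref{thm:del Pezzo}.

Consider a prime divisor $v$ with coefficient $b = 1 - 1/m$ in $\Delta$, and use \eqref{eq:coefficient}.
If $l \nmid v(f)$, then $l \mid m$ and the new coefficient is $1 - l/m$.
If $l \mid v(f)$, then $eb + c < 1$, so $c = 0$ and either $e = 1$ or $m = 1$.
Thus $\cA_v$ is normal for all $v$.
As $X'$ satisfies $S_2$, it is normal, and it is the underlying scheme of the $f$-cover.
We also see that $\Delta'$ has standard coefficients and that the pullback of an orbifold divisor $G$ is an orbifold divisor. Checking at each $v$, we obtain
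\begin{equation} \label{eq:pushforward}
\pi_* \cO_{X'}(\floor{\pi^* G}) = \bigoplus_{j=0}^{l-1} \cO_X(\floor{G + jD}) z^j .
\end{equation}

In general write $n = lq$ with $l$ prime.
Let $\pi_1 \colon X_1 \to X$ be the cyclic cover attached to $qD$ and $f$, with $z_1^l = f$. Then $\divisor(z_1) = q \pi_1^* D$.
Suppose $i \pi_1^* D$ is principal.
By \eqref{eq:pushforward} and Nakayama's lemma, $\cO_{X_1}(i \pi_1^* D)$ has a homogeneous generator $a z_1^j$.
Then $(i + jq) D$ is principal, so $q \mid i$.
Thus $\pi_1^* D$ has order $q$.
By \eqref{eq:pushforward} again, $X'$ is the cyclic cover of $X_1$ attached to $\pi_1^* D$ and $z_1$, and the induction hypothesis applies.
\end{proof}

\begin{cor} \label{cor:index one}
For $(X,\Delta)$ as in Theorem \ref{thm:main}, every index one cover $X'$ is Gorenstein and canonical.
\end{cor}

\begin{proof}
We have $K_{X'} + \Delta' = \divisor(z)$. Hence $\Delta'$ is integral, so $\Delta' = 0$ and $K_{X'}$ is Cartier.
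The log discrepancies are then positive integers, and $X'$ is Cohen--Macaulay by Theorem \ref{thm:known}(\ref{known:CM}).
\end{proof}

\section{Towers of covers} \label{sec:towers}

In this section $R$ is as in Theorem \ref{thm:main} and strictly Henselian, and $X = \Spec R$ is klt.
Since plt blow-ups now lift to $\mu_p$-covers, the boundedness argument of Xu \cite{Xu14} applies to them.

\begin{thm} \label{thm:tower}
Consider towers $X = X_0 \leftarrow X_1 \leftarrow \dots \leftarrow X_r$ in which each step is either a cyclic cover attached to a Weil divisor,
or a connected normal Galois cover of degree prime to $p$ that is \'etale in codimension one.
Then $X_r$ is klt, and the degree of $X_r \to X$ is bounded by a constant depending only on $X$.
\end{thm}

\begin{proof}
We may assume that the cyclic steps have prime degree. Those of degree other than $p$ are of the second kind.
Fix a plt blow-up $Y \to X$ and an integer $N$ with $N(K_Y + E)$ Cartier.
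Let $Y_i$ be the normalization of $Y$ in the function field of $X_i$, and let $E_i$ be the reduced preimage of $E$.

By induction on $i$, the divisor $K_{Y_i} + E_i$ is the pullback of $K_Y + E$, and $Y_i \to X_i$ is a plt blow-up of a klt singularity.
For a step of degree $p$ this follows from Proposition \ref{prop:reduction} and the proof of Theorem \ref{thm:main}.
For a Galois step, $(Y_i,E_i)$ is plt by \cite[Corollary 2.43]{Kol13}, and $E_i$ is irreducible because it is connected.

Let $d$ be the degree of $E_r \to E$ and $e$ the ramification index along $E_r$. The degree of $X_r \to X$ is $de$.
Put $M_r = -(K_{E_r} + \Diff_{E_r}(0))$. It is the pullback of the corresponding divisor $M_0$ on $E$, and $N M_r$ is Cartier.
So the log discrepancies of the log Fano pair $(E_r, \Diff_{E_r}(0))$ are at least $1/N$.
By Alexeev's theorem \cite[Theorem 6.9]{Ale94}, which holds in every characteristic, the surfaces underlying such pairs form a bounded family.
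Hence $M_r^2 = d M_0^2$ is bounded, and so is $d$.

Let $G = -E_r + \divisor(t)$, where $t$ has order one along $E_r$.
By Lemma \ref{lem:restriction}, the coefficients of $\{ iG|_{E_r} \}$ are at most $1 - 1/N$ for all integers $i$. So $N! \, G|_{E_r}$ is integral.
It follows that
\[
N! \, N \, (G|_{E_r} \cdot M_r) = N! \, N \, \frac{d}{e} \, (-E|_E \cdot M_0)
\]
is a positive integer. This bounds $e$.
\end{proof}

\begin{cor} \label{cor:maximal}
There is a finite cover $X^* \to X$ such that $X^*$ is Gorenstein and canonical, $\Cl(X^*)$ is torsion-free,
and every torsor over the regular locus $U$ of $X^*$ under a finite linearly reductive group scheme over $X^*$ extends to $X^*$.
\end{cor}

\begin{proof}
Let $X^*$ be the top of a tower of maximal degree.
Then $\Cl(X^*)$ is torsion-free, so $K_{X^*}$ is Cartier, and $X^*$ is Gorenstein and canonical.
Also $U$ has no nontrivial connected \'etale Galois cover of degree prime to $p$.
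Over a strictly Henselian base, a finite linearly reductive group scheme is an extension of a constant group of order prime to $p$ by a diagonalizable group scheme.
So the torsor reduces to the diagonalizable part, and it suffices to treat $\mu_n$.
Since $\operatorname{Pic}(U) = \Cl(X^*)$ is torsion-free, the Kummer sequence shows that a $\mu_n$-torsor over $U$ is given by a root of a unit of $X^*$.
\end{proof}

\section{Examples} \label{sec:examples}

\begin{thm} \label{thm:examples}
Let $d \geq 3$ and $5 \leq p < 2(s_d - 1)$.
There is a $d$-dimensional klt singularity over $k$ none of whose index one covers is normal and lc.
\end{thm}

For $d = 3$ and $p = 7, 11$, the example is a quotient of the hypersurface
\[
z^p + w^p + x_1^2 + x_2^3 = 0 .
\]
This hypersurface is not lc along the line $z + w = x_1 = x_2 = 0$.
We divide by a $\mu_p$-action that does not preserve this line.
The use of Sylvester's sequence to produce extreme examples is classical (see \cite{Kol94}).

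\begin{proof}
\emph{Step 1. Choice of exponents.}
We find $2 \leq q \leq d-1$ and integers $2 \leq a_1, \dots, a_q < p$ such that $\sigma = \sum 1/a_i$ satisfies
\begin{equation} \label{eq:exponents}
\frac1p < 1 - \sigma < \frac2p .
\end{equation}
Take $q$ with $2(s_q - 1) < p < 2(s_{q+1} - 1)$, put $N = s_q - 1$, and let $a_i = s_i$ for $i < q$.
Then $1 - \sum_{i<q} 1/a_i = 1/N$.
Let $a = a_q$ be the least positive integer with $1/N - 1/a > 1/p$. We have $N + 1 \leq a \leq p - 1$.
If $a = N+1$, then $1 - \sigma = 1/(s_{q+1} - 1) < 2/p$.
Otherwise $\frac{1}{a(a-1)} < \frac{1}{N(N+1)} \leq \frac1p$, and the minimality of $a$ gives $1 - \sigma \leq \frac1p + \frac{1}{a(a-1)} < \frac2p$.

\medskip

\emph{Step 2. A klt quotient.}
Let $g = \sum_{i \leq q} x_i^{a_i}$ and
\[
Z = (z^p + w^p + g = 0) \subset \bA^{d+1} = \Spec k[z,w,x_1,\dots,x_{d-1}].
\]
It is normal, since its singular locus has codimension $q \geq 2$.
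Let $\mu_p$ act with weights $(1,2,0,\dots,0)$.
Then $X_1 = Z/\mu_p$ is a normal principal divisor in the toric variety $V = \bA^{d+1}/\mu_p$, and $V$ is smooth at the codimension one points of $X_1$.

The character lattice of $V$ is $M = \{ m \in \bZ^{d+1} \mid m_z + 2 m_w \equiv 0 \bmod p \}$.
The differences $p e_w - p e_z$ and $a_i e_i - p e_z$ of the exponents of the equation are linearly independent in $M/pM$,
because $p \nmid a_i$ and $e_w - e_z \notin M$.
So every sum of two or more of its terms defines a smooth hypersurface of the torus.
Hence, on a toric resolution of $V$ refining the normal fan of the Newton polyhedron, the strict transform of $X_1$ is smooth and transversal to all orbits.
The toric divisor with primitive vector $n = (n_z, n_w, n_1, \dots, n_{d-1})$ has log discrepancy
\[
A(n) = n_z + n_w + \sum_{i=1}^{d-1} n_i - \min\{ p n_z, p n_w, a_1 n_1, \dots, a_q n_q \}
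\]
with respect to $(V,X_1)$. This is positive since $2/p + \sigma > 1$. By adjunction $X_1$ is klt.

Let $f = -(z/w)^p = 1 + h$, where $h = g/w^p$, and let $D_1 = \frac1p \divisor_{X_1}(f)$.
Write $V_z, V_w$ for the toric divisors of $z$ and $w$. Then $V_w \sim 2V_z$ and $D_1 = (V_z - V_w)|_{X_1}$, so $K_{X_1} \sim 3 D_1$.
The divisor $D_1$ is not principal at the origin. Otherwise $Z$ would have a unit of nonzero weight at the origin, which is a fixed point.

Now take a toric resolution containing the ray of
\[
n = (1/p, 1/p, \lambda/a_1, \dots, \lambda/a_q, 1, \dots, 1), \qquad \lambda \in \bZ_{>1}.
\]
The terms of least weight are $z^p + w^p$, so the corresponding divisor meets the strict transform of $X_1$.
A component of the intersection gives a valuation $v$ centered at the origin. Scaling it like $n$, we have
\[
A_{X_1}(v) = \lambda \sigma + \frac2p + d - q - 2, \qquad v(h) \geq \lambda - 1 .
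\]
By \eqref{eq:exponents} we can fix $\lambda$ so large that
\begin{equation} \label{eq:bad valuation}
A_{X_1}(v) < \Bigl(1 - \frac1p\Bigr) v(h).
\end{equation}

\medskip

\emph{Step 3. Independence of the generator.}
Give the variables positive integer weights making the equation of $Z$ homogeneous. This defines a $\bG_m$-action on $X_1$.
For a large prime $r$, the subgroup $\mu_r$ acts freely away from the origin.
Let $X$ be the localization of $X_1/\mu_r$ at the image $x$ of the origin. It is klt.
The ideal $\idealm_x$ is generated by homogeneous elements of degree at least $r$.
So we can choose $r$ such that $v(\idealm_x) \geq v(h)$.

The functions $f$ and $h$ have degree zero and descend to $X$. Put $D = \frac1p \divisor_X(f)$.
Then $r(K_X - 3D)$ is principal. So the index of $X$ is $pm$ with $m \mid r$, and $mK_X \sim 3mD$.
Let $\tilde X$ be any index one cover.
The intermediate cover $X_2 = \tilde X/\mu_m$ is a cyclic cover attached to $mK_X$.
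Since $p \nmid 3m$, it is also the cyclic cover attached to $D$ and $uf$ for some unit $u$, and we may assume $u - 1 \in \idealm_x$.

Suppose $\tilde X$ is normal and lc.
The morphism $\tilde X \to X_2$ is a tame Galois cover, \'etale in codimension one, so $X_2$ is normal and lc.
By \eqref{eq:coefficient}, the $uf$-cover of $(X,0)$ is then $(X_2,0)$.
Write $uf = 1 + h'$. Then $h' = h + (u-1) f$ satisfies $v(h') \geq v(h)$.
As $X_1 \to X_1/\mu_r$ is tame and \'etale in codimension one, \eqref{eq:bad valuation} gives $A_X(v_0) < (1 - 1/p) v_0(h')$ for the restriction $v_0$ of $v$.
By Lemma \ref{lem:codim one}(\ref{item:h}), $X_2$ is not lc. This is a contradiction.
\end{proof}

\end{document}
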